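\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Bg}{\widetilde{\Box}_g}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}

\title[Sharp lifespan without the quadratic null condition]{Sharp lifespan for a scalar quasilinear wave equation in two space dimensions violating the quadratic null condition}
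\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$ with small $C_c^\infty$ data are global and remain small in three space dimensions, by theorems of Lindblad and Alinhac. We prove that this fails in two space dimensions whenever the quadratic part of the nonlinearity is nontrivial. For all nonzero data of size $\eps$, the time up to which the solution stays smooth and in a fixed small neighborhood of zero is asymptotic to $4\Lambda^{-2}\eps^{-2}\ln^2(1/\eps)$, where $\Lambda>0$ is computed from the Friedlander radiation field. No symmetry or genericity is assumed. For $u_{tt}=(1+u)\Delta u$ and $u_{tt}=(1+u)^2\Delta u$, the lifespan in the whole range of strict hyperbolicity is finite and has the same asymptotics. This happens although the asymptotic equation is globally solvable. We also prove instability of the zero solution for every equation $g^{\alpha\beta}(u,\partial u)\partial_\alpha\partial_\beta u=0$ in which the quadratic null condition fails only through the terms $u\partial^2u$. This is the case not covered by the blowup theorems of Alinhac and Ding--Witt--Yin.
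\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the scalar equation
\begin{equation}\label{qwe}
\Bg u:=g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0\qquad\text{in }\R^{1+2}
\end{equation}
with the data
\begin{equation}\label{init}
(u,u_t)|_{t=0}=(\eps u_0,\eps u_1),\qquad 0<\eps\ll1,
\end{equation}
where $u_0,u_1\in C_c^\infty(\R^2)$ are supported in $\{|x|\le1\}$ and are not both zero. Repeated Greek indices are summed over $0,1,2$, and $\pa_0=\pa_t$. The symmetric matrix $(g^{\alpha\beta})$ is smooth on an open interval containing $0$ and equals $\operatorname{diag}(-1,1,1)$ at $0$. We normalize $g^{00}\equiv-1$ and take the interval such that the spatial block of $g$ is positive definite on it. A \emph{solution} is a smooth solution with values in this interval. It vanishes for $|x|\ge t+1$; see \cite[Corollary I.2.3]{Sogge}.

Our assumption is that the quadratic null condition fails:
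\begin{equation}\label{G}
G(\omega):=\pa_ug^{\alpha\beta}(0)\wh\omega_\alpha\wh\omega_\beta\not\equiv0,\qquad \wh\omega=(-1,\omega),\quad\omega\in\mathbb S^1.
\end{equation}
With our normalization, this says exactly that $\pa_ug(0)\ne0$. The basic examples are
\begin{equation}\label{models}
u_{tt}=(1+u)\Delta u,\qquad u_{tt}=(1+u)^2\Delta u.
\end{equation}

In $\R^{1+3}$, these are the standard examples of small data global existence without the null condition. We show that in $\R^{1+2}$ their lifespan is finite, and that
\[
T_\eps=\Big(\frac4{\Lambda^2}+o(1)\Big)\frac{\ln^2(1/\eps)}{\eps^2}\qquad\text{as }\eps\to0,
\]
with an explicit constant $\Lambda>0$. For general coefficients satisfying \eqref{G}, the same formula gives the time at which the solution ceases to be smooth and small.

\subsection{Background}
Equation \eqref{qwe} belongs to the class
\begin{equation}\label{qwe:gen}
g^{\alpha\beta}(u,\pa u)\pa_\alpha\pa_\beta u=0.
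\end{equation}
Write $g=g(u,\pi)$. The quadratic terms in \eqref{qwe:gen} are described by $G$ and by
\[
G_1(\omega):=\pa_{\pi_\mu}g^{\alpha\beta}(0,0)\wh\omega_\alpha\wh\omega_\beta\wh\omega_\mu,
\]
and the quadratic null condition is $G\equiv G_1\equiv0$.

Suppose first that this condition holds. Then small solutions in $\R^{1+2}$ are almost global, and they are global if the cubic null condition holds too; see Alinhac \cite{Al01} and Zha \cite{Zha}. Yu \cite{Yu} recently showed that the cubic null condition is not necessary. For \eqref{qwe} with $G\equiv0$, a sign condition on the cubic terms is enough.

Suppose next that $G_1\not\equiv0$. Then, for data satisfying a nondegeneracy condition, $\pa^2u$ blows up at a time comparable to $\eps^{-2}$. This is due to Alinhac \cite{Al99a,Al99b} when $g=g(\pa u)$, and to Ding--Witt--Yin \cite{DWY} when $G\not\equiv0$. Equations in divergence form such as $u_{tt}=\operatorname{div}(c(u)^2\nabla u)$ with $c'(0)\ne0$ also blow up on this time scale \cite{LWY,DWY15}. In all these results the asymptotic equation itself blows up, and its blowup time determines the lifespan.

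The remaining case, $G\not\equiv0$ and $G_1\equiv0$, is recorded as open in \cite[Section 1.1]{Yu}, as part of the question of whether the quadratic null condition is necessary for global existence. It contains \eqref{qwe}. The general theory gives existence for $t\le c\eps^{-2}$; see \cite[Remark 1.3]{DWY}. We know of no earlier upper bound.

In $\R^{1+3}$, global existence for \eqref{qwe} was proved by Lindblad \cite{Li92} in the radial case, by Alinhac \cite{Al03} for the second equation in \eqref{models}, and by Lindblad \cite{Li08} in general. The equation is a model for the weak null condition of Lindblad--Rodnianski \cite{LR}. Loss of hyperbolicity for equations like \eqref{models} is known in one space dimension \cite{KS,Sug}. Speck \cite{Speck} proved it in three dimensions for data whose spatial derivatives are nonlinearly small compared with $u_t$. That condition is not satisfied by \eqref{init} as $\eps\to0$.

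\subsection{The reduced system}
Write $x=r\omega$ and $\omega=(\cos\theta,\sin\theta)$. The Friedlander radiation field of $(u_0,u_1)$ is
\begin{equation}\label{F0}
F_0(q,\omega)=\frac1{2\sqrt2\,\pi}\int_q^\infty\frac{\mathsf Ru_1(p,\omega)-\pa_p\mathsf Ru_0(p,\omega)}{\sqrt{p-q}}\,dp,
\end{equation}
where $\mathsf R$ is the Radon transform. It is smooth, vanishes for $q\ge1$, satisfies $|\pa_q^k\pa_\theta^jF_0|\lesssim(1+|q|)^{-\frac12-k}$, and is not identically zero; see \cite[Section 6.2]{Ho}. We set
\begin{equation}\label{Lambda}
A:=\pa_qF_0,\qquad B:=GA,\qquad\Lambda:=\max_{\R\times\mathbb S^1}B.
\end{equation}
Since $G$ has finitely many zeros, there is a direction in which $G\neq0$ and $F_0\not\equiv0$. In that direction $A$ takes both signs. Hence $\Lambda>0$.

The following formal computation explains our result. The ansatz $u\approx\eps r^{-1/2}V(s,\rho,\omega)$, with $s=\eps\sqrt t$ and $\rho=r-t$, leads to
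\[
V_{s\rho}+GVV_{\rho\rho}=0,\qquad V|_{s=0}=F_0.
\]
Let $\rho=Y(s,q,\omega)$ be the characteristic starting at $q$. Along it,
\[
V_\rho=A,\qquad Y_q=e^{sB},\qquad V=-\int_q^1Ae^{sB}\,dq'.
\]
Characteristics never meet, and $V$ is global with at most exponential growth. This is the weak null condition. Where $B>0$ the characteristics spread while the slope is conserved, so the amplitude grows like $e^{\Lambda s}$. In three dimensions $s=\eps\ln t$, and this growth is harmless. In two dimensions it gives $u\approx\eps^2e^{\Lambda s}$ up to powers of $s$, which is of order one when $\Lambda s\approx2\ln(1/\eps)$.

\subsection{The main theorems}
For $\delta>0$, let $T_\eps(\delta)$ be the supremum of all $T$ such that the Cauchy problem has a solution on $[0,T]\times\R^2$ with $|u|<\delta$.

\begin{thm}\label{thm:main}
Assume \eqref{G}. There is $\delta_0=\delta_0(g,u_0,u_1)>0$ such that the problem \eqref{qwe}--\eqref{init} satisfies
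\[
\lim_{\eps\to0}\frac{\eps\sqrt{T_\eps(\delta)}}{\ln(1/\eps)}=\frac2\Lambda\qquad\text{for every }\delta\in(0,\delta_0].
\]
Moreover, for each $0<K<\Lambda^{-2}$ there are $c,C>0$ such that, for all small $\eps$,
\[
|u|\le\eps^c,\qquad|\pa u|\le C\eps(1+t)^{-\frac12}\qquad\text{for }0\le t\le4K\eps^{-2}\ln^2(1/\eps).
\]
\end{thm}

For isotropic equations we can follow the solution to large amplitude.

\begin{thm}\label{thm:deg}
Let $u_*<0$. Let $\varphi\in C^\infty([u_*,\infty))$ be positive on $(u_*,\infty)$ and nondecreasing on $[u_*,0]$, with $\varphi(0)=1$ and $\varphi'(0)>0$. Let $T_\eps$ be the supremum of all $T$ such that
\[
u_{tt}=\varphi(u)\Delta u
\]
has a smooth solution $u>u_*$ on $[0,T]\times\R^2$ with the data \eqref{init}. Then $T_\eps<\infty$ for all small $\eps$, and
\[
\lim_{\eps\to0}\frac{\eps\sqrt{T_\eps}}{\ln(1/\eps)}=\frac2{\varphi'(0)\max\pa_qF_0}.
\]
In particular, taking $u_*=-1$, this is the lifespan of both equations in \eqref{models} as strictly hyperbolic equations.
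\end{thm}

The instability persists when the coefficients also depend on $\pa u$.

\begin{thm}\label{thm:gen}
Let $g(u,\pi)$ be smooth near $(0,0)$ and normalized as above, with $G\not\equiv0$ and $G_1\equiv0$. Suppose that for some $q_*<1$,
\begin{equation}\label{H}
B\ge0\ \text{ on }[q_*,1]\times\mathbb S^1,\qquad\Lambda_*:=\max_{[q_*,1]\times\mathbb S^1}B>0.
\end{equation}
Then there is $\delta_0>0$ such that the problem \eqref{qwe:gen}, \eqref{init} satisfies
\[
\limsup_{\eps\to0}\frac{\eps\sqrt{T_\eps(\delta_0)}}{\ln(1/\eps)}\le\frac2{\Lambda_*}.
\]
For every such $g$ there exist data satisfying \eqref{H}.
\end{thm}

\begin{rmk}
The hypotheses of Theorems~\ref{thm:main} and~\ref{thm:gen} concern $g$ only near the origin, and the conclusion is that the solution cannot remain smooth and small. Thus, in the case $G\not\equiv0$, $G_1\equiv0$, no condition on the cubic or higher-order terms of \eqref{qwe:gen} can restore the stability of the zero solution. For general $g$ we make no claim about what happens after $u$ has become large.
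\end{rmk}

\begin{rmk}
For \eqref{models}, we prove that $1+u$ reaches zero by the stated time unless smoothness has been lost before. We do not locate the first point of breakdown, and we do not study continuation beyond the loss of strict hyperbolicity.
\end{rmk}

\subsection{Proof sketch and paper organization}
There are two difficulties. First, by the time $s\sim\ln(1/\eps)$, the characteristics with $B<0$ have been compressed by a power of $\eps$, and that power can be arbitrarily large. So $\pa^2u$ may be huge long before $u$ is. Second, the asymptotic equation is no longer accurate when $u$ is of order one, which is the regime needed for an upper bound.

Section~\ref{sec:prelim} treats early times. In Section~\ref{sec:approx} we construct an approximate solution of arbitrarily high order near the light cone. We use the Lagrangian form of the equation, which is Alinhac's blowup system \cite{Al99a,Al99b}. With the slope $u_\rho$ and the \emph{logarithm} of $Y_q$ as unknowns, no negative power of $Y_q$ occurs, so compression costs nothing.

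In Section~\ref{sec:energy} we show that the true solution follows the approximate one. The loss is a fixed power of $\eps$, which the high order of the approximation absorbs, as in the work of Gu\`es \cite{Gues} and Grenier \cite{Grenier}. The combination of a ghost weight with a weighted Poincar\'e inequality comes from \cite{Al01,Al03,Li08}. The idea of putting the Jacobian of the characteristic flow into the weight is taken from Yu \cite{Yu}. In Section~\ref{sec:lower} we control the interior with a scale-invariant energy estimate and obtain the lower bound.

Section~\ref{sec:upper} deals with the second difficulty. Behind the front, the solution is nearly affine, and affine functions solve \eqref{qwe} exactly. In this region the surfaces $r-t=\text{const}$ are spacelike, so we use the logarithm of the distance to the front as a time variable. The geometry resembles that near a horizon with the red-shift effect \cite{DR}. We show that perturbations grow at most like the power $\frac32$ of the distance, while the errors vanish to higher order. This carries the approximation up to amplitude of order one.

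In Section~\ref{sec:deg} we prove Theorem~\ref{thm:deg} by a degenerate energy estimate in the manner of Speck \cite{Speck}. In Section~\ref{sec:gen} we prove Theorem~\ref{thm:gen}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Convention}
We set
\[
h=\eps^2,\qquad\ell=\ln(1/h),\qquad t_0=\ell^{-2},\qquad Q=h^{-3/4},\qquad\lra q=(1+q^2)^{1/2}.
\]
Constants may depend on $g,u_0,u_1$, on parameters that have been fixed, and on the number of derivatives taken. They never depend on $\eps$. Each estimate is asserted for $\eps$ below a threshold with the same dependence, and $o(1)$ refers to $\eps\to0$. The symbol $\pa^k$ stands for Cartesian derivatives of order $k$ in $(t,x)$, and $\pa^{\le k}$ for those of order at most $k$. For covectors we write $g(\nu,\nu')=g^{\alpha\beta}\nu_\alpha\nu'_\beta$.

\subsection{Commuting vector fields}
Let $Z$ range over the translations, the rotation, the boosts and the scaling field. For $\phi$ vanishing for $r\ge t+1$, the Klainerman--Sobolev and Hardy inequalities read
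\begin{equation}\label{KS}
\lra t^{\frac12}\lra{r-t}^{\frac12}|\phi|\lesssim\norm{Z^{\le2}\phi}_{L^2},\qquad\norm{\lra{r-t}^{-1}\phi}_{L^2}\lesssim\norm{\pa\phi}_{L^2};
\end{equation}
see \cite{Ho,Sogge} and \cite[Section 6.2]{Yu}. We also have $\lra{r-t}|\pa\phi|\lesssim|Z\phi|$. Let $u_{\rm lin}$ be the free wave with data $(u_0,u_1)$. By \cite[Theorem 6.2.1]{Ho}, for bounded $r-t$ and large $t$,
\begin{equation}\label{Fr}
|Z^k(u_{\rm lin}-r^{-\frac12}F_0(r-t,\omega))|\lesssim t^{-\frac32}.
\end{equation}

\begin{lem}\label{lem:early}
Fix $N\ge6$. The solution exists for $0\le t\le4\eps^{-2}\ell^{-2}$, and there
\[
\norm{\pa Z^{\le N}u}_{L^2}\lesssim\eps,\qquad\norm{\pa Z^{\le N-1}(u-\eps u_{\rm lin})}_{L^2}\lesssim\eps^2\lra t^{\frac12}.
\]
\end{lem}

\begin{proof}
Let $E=\norm{\pa Z^{\le N}u}_{L^2}$. By \eqref{KS} and integration in $r$,
\begin{equation}\label{early:pt}
\lra{r-t}^{-\frac12}|Z^{\le N-2}u|+\lra{r-t}^{\frac12}|\pa Z^{\le N-2}u|\lesssim\lra t^{-\frac12}E.
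\end{equation}
As long as $E$ is small, commuting the equation gives
\begin{equation}\label{early:comm}
|\Bg Z^{\le N}u|+|\Box Z^{\le N-1}u|\lesssim\sum_{j+k\le N,\ k<N}\frac{|Z^ju|}{\lra{r-t}}\,|\pa Z^{\le k+1}u|.
\end{equation}
In each product, one factor is bounded by \eqref{early:pt} and the other has $L^2$ norm $O(E)$. The energy inequality yields $E(t)\lesssim\eps+\int_0^t\lra{t'}^{-1/2}E^2\,dt'$. Since $\eps\lra t^{1/2}\lesssim\ell^{-1}$, a continuity argument gives $E\lesssim\eps$. The functions $Z^k(u-\eps u_{\rm lin})$ have data of size $O(\eps^2)$, so the second bound follows from \eqref{early:comm} and the energy inequality for $\Box$.
\end{proof}

\subsection{Rescaling}
Equation \eqref{qwe} is invariant under dilations. \emph{From now on, $u(t,x)$ denotes the original solution evaluated at $(t/h,x/h)$.} The time in Theorem~\ref{thm:main} then corresponds to $t=(\ell/\Lambda)^2$.

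For $t_0\le t\le4t_0$ and $q\ge-4Q$, put $\mathsf u(t,q,\theta)=h^{-1}t^{1/2}u(t,(t+hq)\omega)$. In this region, $t\pa_t$, $\pa_\theta$ and $\lra q\pa_q$ are combinations of the fields $Z$, with coefficients that stay bounded under repeated application of these three operators. Hence \eqref{early:pt} gives
\begin{equation}\label{conormal}
|(t\pa_t)^i\pa_\theta^j(\lra q\pa_q)^k\mathsf u|\lesssim\lra q^{\frac12}.
\end{equation}
Set $A_\eps=\pa_q\mathsf u(t_0,\cdot)$ and $B_\eps=GA_\eps$. By \eqref{conormal}, Lemma~\ref{lem:early} and \eqref{Fr},
\begin{equation}\label{Aeps}
|\pa_\theta^j(\lra q\pa_q)^kA_\eps|\lesssim\lra q^{-\frac12},\qquad A_\eps-A=O(\ell^{-1})\ \text{ in }C^k\text{ on bounded sets}.
\end{equation}
Lemma~\ref{lem:early} and $\lra{r-t}|\pa\phi|\lesssim|Z\phi|$ also give, after rescaling,
\begin{equation}\label{int:data}
\norm{\pa^2u(t_0)}_{L^2(r\le t_0-hQ)}\lesssim\frac{\eps}{hQ}=h^{\frac14},\qquad\norm{\pa u(t_0)}_{L^\infty(r\le t_0-hQ)}\lesssim\ell h^{\frac38}.
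\end{equation}

\subsection{The energy identity}
Given $\phi$, set $J^\alpha=\delta_0^\alpha\,g(d\phi,d\phi)-2\phi_t\,g^{\alpha\beta}\pa_\beta\phi$. For small $u$,
\[
J^0\sim|\pa\phi|^2,\qquad\pa_\alpha J^\alpha=-2\phi_t\Bg\phi+O(|\pa g||\pa\phi|^2).
\]
Let $\nu$ be a covector with $\nu_0<0$, and put $\wh\phi=d\phi-(\phi_t/\nu_0)\nu$. Expanding $g(\wh\phi,\wh\phi)$ gives
\begin{equation}\label{flux}
J^\alpha\nu_\alpha=-|\nu_0|\,g(\wh\phi,\wh\phi)+|\nu_0|^{-1}\phi_t^2\,g(\nu,\nu).
\end{equation}
Since $\wh\phi_0=0$, we have $g(\wh\phi,\wh\phi)\sim|\wh\phi|^2$. In particular $J^\alpha\nu_\alpha\le0$ if $g(\nu,\nu)\le0$. For a region $\Omega=\{f\ge0\}$ with time slices $\Omega_t$ and a weight $w$,
\begin{equation}\label{energy}
\frac d{dt}\int_{\Omega_t}wJ^0\,dx=\int_{\Omega_t}(w\,\pa_\alpha J^\alpha+J^\alpha\pa_\alpha w)\,dx+\int_{\pa\Omega_t}wJ^\alpha\pa_\alpha f\,\frac{dS}{|\nabla_xf|}.
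\end{equation}

\section{An approximate solution near the light cone}\label{sec:approx}

\subsection{The Lagrangian formulation}
Use the coordinates $\rho=r-t$ and $z=(t,\theta)$. In this subsection the indices $j,k$ are summed over $\{t,\theta\}$. Equation \eqref{qwe} becomes
\begin{equation}\label{polar}
a\,u_{\rho\rho}+2b^ju_{\rho j}+c^{jk}u_{jk}+f^\rho u_\rho+f^\theta u_\theta=0,
\end{equation}
where $a=g(d\rho,d\rho)$, $b^j=g(d\rho,dz^j)$, $c^{jk}=g(dz^j,dz^k)$, $f^\rho=\Bg\rho$ and $f^\theta=\Bg\theta$. We have $c^{tt}=-1$ and $a=Gu+O(u^2)$. Moreover,
\begin{equation}\label{coef}
a,\quad b^t-1,\quad rb^\theta,\quad rc^{t\theta},\quad r^2c^{\theta\theta}-1,\quad rf^\rho-1,\quad r^2f^\theta
\end{equation}
are smooth functions of $(u,\theta)$ that vanish at $u=0$.

Let $P,\lambda$ be smooth functions of $(t,q,\theta)$ that vanish for $q\ge1$. Set
\begin{equation}\label{YU}
\kappa=he^\lambda,\qquad Y=h+\int_1^q\kappa\,dq',\qquad U=\int_1^qP\kappa\,dq'.
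\end{equation}
Since $Y_q=\kappa>0$, we can define a function $u$ by $u=U$ at $\rho=Y$. Then
\begin{equation}\label{du}
du=P\nu+U_j\,dz^j,\qquad\nu:=\kappa\,dq=d\rho-Y_j\,dz^j.
\end{equation}
The chain rule gives $u_{\rho\rho}=P_q/\kappa$, $u_{\rho j}=P_j-Y_jP_q/\kappa$ and
\[
u_{jk}=U_{jk}-PY_{jk}-P_jY_k-P_kY_j+Y_jY_kP_q/\kappa.
\]
Therefore
\begin{equation}\label{ET}
g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=\kappa^{-1}P_q\,\cE+\cT,
\end{equation}
where, with the coefficients evaluated at $u=U$ and $r=t+Y$,
\begin{align*}
\cE&=g(\nu,\nu)=a-2b^jY_j+c^{jk}Y_jY_k,\\
\cT&=2(b^j-c^{jk}Y_k)P_j+c^{jk}(U_{jk}-PY_{jk})+f^\rho P+f^\theta(U_\theta-PY_\theta).
\end{align*}
Note that $\cE=0$ at $q=1$. Since $U_q=\kappa P$ and $Y_{jq}=\kappa\lambda_j$,
\[
\kappa^{-1}\pa_q\cE=P\,(\pa_ug)(\nu,\nu)-2(b^j-c^{jk}Y_k)\lambda_j-2(\pa_rb^j)Y_j+(\pa_rc^{jk})Y_jY_k.
\]
We define $\cN=(\cN_1,\cN_2)=\cN[P,\lambda]$ by
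\begin{equation}\label{N}
\cT=2P_t+t^{-1}P-\cN_1,\qquad-\kappa^{-1}\pa_q\cE=2\lambda_t-GP-\cN_2.
\end{equation}
By \eqref{coef} and $r^{-1}-t^{-1}=-Y/(rt)$, these remainders have the following structure.
\begin{itemize}
\item[(S)] Each $\cN_i$ is a finite sum of products. Each product consists of a smooth function of $(U,\theta)$, factors from $t^{-1}$, $r^{-1}$ and $\pa_z^{\le1}(P,\lambda)$, and \emph{at least one} factor from $\pa_z^{\le2}(U,Y)$.
\end{itemize}

Dropping $\cN$ leads to the profile
\[
\bar P=t^{-\frac12}A_\eps,\qquad\bar\lambda=\sigma B_\eps,\qquad\sigma:=\sqrt t-\sqrt{t_0}.
\]
Let $\bar Y,\bar U,\bar u$ be the corresponding functions. From \eqref{YU} we get $2\bar Y_t=G\bar U$. Thus $2\bar P_t+t^{-1}\bar P=0$ reads, in the coordinates $(t,\rho,\theta)$,
\begin{equation}\label{ubar}
G\bar u\,\bar u_{\rho\rho}+2\bar u_{\rho t}+t^{-1}\bar u_\rho=0.
\end{equation}

\subsection{Construction of the approximate solution}
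Fix $K>0$ and $\gamma\in(0,\frac15]$.

\begin{defn}
A pair $(T,q_-)$ with $1\le T\le K\ell^2$ and $-Q\le q_-<1$ is \emph{admissible} if
\begin{equation}\label{adm}
h\lra qe^{\bar\lambda}\le h^\gamma\qquad\text{on }[t_0,T]\times[q_-,1]\times\mathbb S^1.
\end{equation}
We work on $\mathcal R=[t_0,T]\times[q_--\ell^{-1},1]\times\mathbb S^1$. We write $f\in\cO(h^b)$ if, for every $k$, any $k$ of the operators $\pa_t,\pa_\theta,\lra q\pa_q$ applied to $f$ give a function bounded by $\ell^{C_k}h^b$.
\end{defn}

All estimates in this section and the next are uniform in the admissible pair. Since $|\bar\lambda_q|\lesssim\ell$, the bound \eqref{adm} holds on $\mathcal R$ up to a constant. By \eqref{Aeps}, we have $\bar P,\bar\lambda\in\cO(1)$ and $h\lra qe^{\bar\lambda}\in\cO(h^\gamma)$.

\begin{lem}\label{lem:gain}
If $(P-\bar P,\lambda-\bar\lambda)\in\cO(h^\gamma)$, then $\lra q\kappa$, $U$, $Y$ and $\cN$ belong to $\cO(h^\gamma)$. If two such pairs differ by $\cO(h^b)$, then the corresponding functions $\lra q\kappa$, $U$, $Y$ and $\cN$ differ by $\cO(h^{b+\gamma})$.
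\end{lem}

\begin{proof}
For $\lra q\kappa$, write it as $h\lra qe^{\bar\lambda}\cdot e^{\lambda-\bar\lambda}$. For $U$ and $Y$, use \eqref{YU} and $\int_{-2Q}^1\lra q^{-1}dq\lesssim\ell$. In particular $r\sim t$. Now consider a product in (S). Its factors from $\pa_z^{\le2}(U,Y)$ are in $\cO(h^\gamma)$ and have differences in $\cO(h^{b+\gamma})$. The other factors are in $\cO(1)$ and have differences in $\cO(h^b)$. Both claims for $\cN$ follow.
\end{proof}

To start the construction, we put the true solution in Lagrangian form for a short time.

\begin{lem}\label{lem:exact}
For $t_0\le t\le4t_0$ and $q\ge-2Q$, the solution $u$ is represented by a pair $(P^e,\lambda^e)\in\cO(1)$ with $\cE=\cT=0$. This pair equals $(\bar P,\bar\lambda)$ at $t=t_0$. Moreover, $\lambda^e$ is bounded and $\cN[P^e,\lambda^e]\in\cO(h^{1/4})$.
\end{lem}

\begin{proof}
We solve the eikonal equation $\cE=0$ for $Y$, with $U=u|_{\rho=Y}$ and $Y=hq$ at $t=t_0$. Fix $q'\in[-2Q,1]$, set $D=h(2-q')\lesssim h^{1/4}$, and write $Y=hq'+D\wh Y$ and $t=t_0\wh t$. By \eqref{conormal}, for $|\wh Y|\le\frac12$ the function $u/D$ is $O(\ell)$ in every $C^k$ norm in $(\wh t,\theta,\wh Y)$. Hence $t_0a/D=O(\ell^{-1})$. Multiplying $\cE=0$ by $t_0/D$ gives
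\[
2\wh Y_{\wh t}=t_0a/D+O(h^{\frac14}\ell^C)
\]
for bounded first derivatives of $\wh Y$. This can be solved for $\wh Y_{\wh t}$. The result is a Hamilton--Jacobi equation on $[1,4]\times\mathbb S^1$ whose Hamiltonian is $O(\ell^{-1})$ in every $C^k$ norm.

Take the constant initial values $(q-q')/(2-q')\in[-\frac14,\frac14]$. The method of characteristics gives a smooth solution, which differs from its initial value by $O(\ell^{-1})$ in every $C^k$ norm, including derivatives with respect to the initial value. By uniqueness, the solutions for different $q'$ agree, and $Y=hq$ for $q\ge1$. In particular $Y_q=h(1+O(\ell^{-1}))$.

Set $\lambda^e=\ln(Y_q/h)$ and $P^e=u_\rho|_{\rho=Y}$. These functions are in $\cO(1)$, the identities \eqref{YU} hold, and $U,Y\in\cO(h^{1/4})$. Finally, $\cT=0$ by \eqref{ET}, and (S) gives the bound for $\cN$.
\end{proof}

\begin{prop}\label{prop:approx}
For every $n\ge1$ and every admissible pair, there is $(P,\lambda)$ on $\mathcal R$, extending smoothly by zero to $q\ge1$, such that
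\begin{equation}\label{approx}
\begin{gathered}
P-\bar P,\ \lambda-\bar\lambda,\ \lra q\kappa,\ U,\ Y\in\cO(h^\gamma),\\
U-\bar U,\ Y-\bar Y\in\cO(h^{2\gamma}),\qquad\cE,\cT\in\cO(h^{n\gamma}).
\end{gathered}
\end{equation}
The function $u_a$ represented by this pair equals $u$ for $t_0\le t\le2t_0$. Moreover,
\begin{equation}\label{ua1}
\kappa\ge h^{C_0},\qquad|\pa u_a|+\kappa\lra q|\pa^2u_a|+|\lambda_t|+r^{-1}|\lambda_\theta|\le C_0t^{-\frac12},
\end{equation}
\begin{equation}\label{ua2}
|\lambda_q|\le C_0\ell\lra q^{-\frac32}+\lra q^{-1},\qquad|\pa^ku_a|\le h^{-C_k},\qquad|\pa^kR_a|\le h^{n\gamma-C_k},
\end{equation}
where $R_a=g^{\alpha\beta}(u_a)\pa_\alpha\pa_\beta u_a$. The constants in \eqref{ua1}--\eqref{ua2} do not depend on $n$, although the threshold for $\eps$ does.
\end{prop}

\begin{proof}
Given $N=(N_1,N_2)$, define $\mathcal SN=(P,\lambda)$ by
\[
P=\bar P+\frac1{2\sqrt t}\int_{t_0}^t\sqrt{t'}\,N_1\,dt',\qquad\lambda=\frac12\int_{t_0}^t(GP+N_2)\,dt'.
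\]
Then $\mathcal S0=(\bar P,\bar\lambda)$, and $N-N'\in\cO(h^b)$ implies $\mathcal SN-\mathcal SN'\in\cO(h^b)$. Let $\chi$ be a smooth cutoff equal to $1$ on $[1,2]$ and to $0$ on $[3,\infty)$. Put
\[
(P^0,\lambda^0)=\mathcal S\big(\chi(t/t_0)\cN[P^e,\lambda^e]\big),\qquad(P^{i+1},\lambda^{i+1})=\mathcal S\cN[P^i,\lambda^i].
\]
All iterates vanish for $q\ge1$. They all equal $(P^e,\lambda^e)$ for $t\le2t_0$, since that pair is a fixed point there. By Lemma~\ref{lem:gain} and induction, each iterate differs from $(\bar P,\bar\lambda)$ by $\cO(h^\gamma)$, and the iterates $i$ and $i-1$ differ by $\cO(h^{i\gamma})$.

Take the $n$th iterate. By \eqref{N},
\[
(\cT,-\kappa^{-1}\pa_q\cE)=\cN[P^{n-1},\lambda^{n-1}]-\cN[P^n,\lambda^n]\in\cO(h^{n\gamma}).
\]
Integrating from $q=1$ gives the bound for $\cE$. The rest of \eqref{approx} follows from Lemma~\ref{lem:gain}.

By \eqref{Aeps}, the bounds for $\kappa$ and for the derivatives of $\lambda$ in \eqref{ua1}--\eqref{ua2} hold for the profile, and $|\bar P|+\lra q|\bar P_q|\lesssim t^{-1/2}$. Since $t^{-1/2}\gtrsim\ell^{-1}$, corrections in $\cO(h^\gamma)$ are absorbed for small $\eps$. The bounds for $\pa u_a$ and $\pa^2u_a$ then follow from \eqref{du}, from $\pa^2u_a=\kappa^{-1}P_q\,\nu\otimes\nu+O(\ell^C)$, and from $\kappa\lra q\in\cO(h^\gamma)$. Each further Cartesian derivative costs at most one factor $\kappa^{-1}$ and a power of $\ell$. Any power of $\ell$ is at most $h^{-1}$ for small $\eps$. With \eqref{ET}, this proves the remaining bounds.
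\end{proof}

\section{Energy estimates and Poincar\'e's estimates}\label{sec:energy}

In this section, $q$ is the function of $(t,x)$ determined by $\rho=Y(t,q,\theta)$, with $Y$ from Proposition~\ref{prop:approx}. No assumption is made on the solution in the interior region.

\begin{prop}\label{prop:stab}
Fix $K,\gamma$ and positive integers $m,N$. For every sufficiently large $n$, the following holds for small $\eps$. If $(T,q_-)$ is admissible and $u$ is a solution on $[0,T']$ with $T'\le T$, then
\[
|\pa^{\le m}(u-u_a)|\le h^N\qquad\text{for }t_0\le t\le T',\ q\ge q_-.
\]
\end{prop}

\begin{proof}
We may assume that $m\ge4$, $N\ge C_0+2$ and $n\gamma\ge N+1$. All constants in this proof are independent of $n$. Set
\[
v=u-u_a,\qquad\wt q=q+\frac{T-t}{\ell T},\qquad\Omega=\{t_0\le t\le T',\ \wt q\ge q_-\}.
\]
Then $v$ is defined on $\Omega$ and vanishes for $t\le2t_0$ and for $q\ge1$. We assume that $|\pa^{\le m}v|\le h^N$ in $\Omega$ up to some time, and we improve this bound. By \eqref{ua1}, we have $|\pa g|\lesssim t^{-1/2}$, where $g=g(u)$. The equation for $v$ is
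\begin{equation}\label{eq:v}
\Bg v=-\big(g^{\alpha\beta}(u)-g^{\alpha\beta}(u_a)\big)\pa_\alpha\pa_\beta u_a-R_a.
\end{equation}

The covector $\kappa\,d\wt q=\nu-\frac\kappa{\ell T}dt$ has negative time component. Since $g(\nu,dt)=1+o(1)$,
\[
\kappa^2g(d\wt q,d\wt q)=\cE+O(|v|)-(2+o(1))\frac\kappa{\ell T}<0.
\]
By \eqref{flux}, for any $\phi$ we get
\begin{equation}\label{sign}
J^\alpha\pa_\alpha\wt q\le0.
\end{equation}
In particular, the boundary term in \eqref{energy} is nonpositive.

\emph{Step 1: the weight.} Define
\[
w=\kappa e^{\psi(q)},\qquad\psi'=C_0\ell\lra q^{-\frac32}+\lra q^{-1},\qquad\psi(1)=0.
\]
Then $|\psi|\lesssim\ell$, so $h^C\le w\le h^{-C}$. By \eqref{ua2}, $0\le\lambda_q+\psi'\lesssim\ell$. We have
\[
d\ln w=(\lambda_q+\psi')\,d\wt q+\Big(\lambda_t+\frac{\lambda_q+\psi'}{\ell T}\Big)dt+\lambda_\theta\,d\theta.
\]
The last two covectors are $O(t^{-1/2})$, so \eqref{sign} gives $J^\alpha\pa_\alpha w\le Ct^{-1/2}wJ^0$.

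\emph{Step 2: the Poincar\'e inequality.} Fix $(t,\theta)$. Integrate by parts over the interval of $q\le1$ that lies in $\Omega$. The boundary term at the lower end and the term containing $\psi'$ are nonpositive, so
\[
\int\frac{v^2e^\psi}{(2-q)^2}\,dq\le2\int\frac{|vv_q|e^\psi}{2-q}\,dq,\qquad\text{and hence}\qquad\int\frac{v^2e^\psi}{(2-q)^2}\,dq\le4\int v_q^2e^\psi\,dq.
\]
Since $v_q=\kappa\pa_rv$, $dx=r\kappa\,dq\,d\theta$ and $r\sim t$, this gives
\begin{equation}\label{poincare}
\int_{\Omega_t}\frac{v^2}{\kappa^2\lra q^2}\,w\,dx\lesssim\int_{\Omega_t}|\pa v|^2w\,dx.
\end{equation}

\emph{Step 3: the basic estimate.} By \eqref{eq:v} and \eqref{ua1},
\[
|\Bg v|\lesssim t^{-\frac12}\frac{|v|}{\kappa\lra q}+|R_a|.
\]
Let $E^2=\int_{\Omega_t}wJ^0\,dx$ with $\phi=v$. Steps 1 and 2 and \eqref{energy} give
\[
(E^2)'\le Ct^{-\frac12}E^2+h^{n\gamma-C}E.
\]
The Gronwall factor is at most $e^{C\sqrt T}\le h^{-C}$. Using \eqref{poincare} once more and removing the weight, we obtain $\norm{\pa^{\le1}v}_{L^2(\Omega_t)}\le h^{n\gamma-C}$.

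\emph{Step 4: higher derivatives.} Apply $\pa^j$ to \eqref{eq:v}, with $1\le j\le m+1$. The only commutator terms with $j+1$ derivatives on $v$ have the form $\pa g\cdot\pa^{j+1}v$. In a term with several factors of $v$, all but one carry at most $m$ derivatives. Hence
\begin{equation}\label{higher}
|\Bg\pa^jv|\le C_mt^{-\frac12}|\pa^{j+1}v|+h^{-C_m}|\pa^{\le j}v|+h^{n\gamma-C_m}.
\end{equation}
Use \eqref{energy} with $w=1$ and $\phi=\pa^jv$, and induct on $j$. This gives $\norm{\pa^{\le m+2}v}_{L^2(\Omega_t)}\le h^{n\gamma-C_m'}$.

The set $\Omega_t$ is the exterior of a curve $r=r(\theta)$ with $|r'|/r=o(1)$. Each of its points is thus the vertex of a sector of radius $1$ and opening $\pi/2$ contained in $\Omega_t$. Sobolev's inequality on these sectors gives $|\pa^{\le m}v|\lesssim h^{n\gamma-C'_m}$. If $n\gamma\ge N+C_m'+1$, the assumed bound is improved, and the proposition follows by continuity.
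\end{proof}

\section{The lower bound}\label{sec:lower}

Fix $0<K<\Lambda^{-2}$, and choose $\gamma\in(0,\frac15]$ with $\sqrt K\Lambda<1-2\gamma$. We claim that $(T,q_-)=(K\ell^2,-Q)$ is admissible. By \eqref{Aeps}, $\max B_\eps\to\Lambda$, so $e^{\bar\lambda}\le h^{-1+2\gamma}$. This gives \eqref{adm} for $\lra q\le\ell^2$. For $\lra q\ge\ell^2$ we have $\bar\lambda=O(1)$, and \eqref{adm} follows from $hQ=h^{1/4}$.

Apply Proposition~\ref{prop:stab} with $m=4$ and $N$ large. As long as the solution exists and $t\le T$,
\begin{equation}\label{ext}
|u|\le h^\gamma\ell^C,\qquad|\pa u|\lesssim t^{-\frac12}\qquad\text{for }q\ge-Q.
\end{equation}
Let $\Sigma=\{q=-Q\}$, and let $\Omega_t^-=\{r<t+Y(t,-Q,\theta)\}$ be the region inside it. On $\Sigma$, the function $\bar P$ and its derivatives in $z$ are $O(\ell^CQ^{-1/2})$. By \eqref{du}, \eqref{approx} and Proposition~\ref{prop:stab}, on $\Sigma$ we have
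\begin{equation}\label{bdry}
|\pa u|+|\pa_z(\pa u|_\Sigma)|\le h^\gamma\ell^C,\qquad|g(\nu,\nu)|\,|\pa^2u|^2\le h.
\end{equation}

We now assume that
\begin{equation}\label{boot:int}
|\pa u|\le h^{\gamma/2}\qquad\text{in }\Omega_t^-
\end{equation}
up to some time not exceeding $T$. By \eqref{int:data}, this holds strictly at $t_0$. Integrating inward from $\Sigma$, we find that $|u|\le h^{\gamma/2}\ell^C$ and $|\pa u|\lesssim t^{-1/2}$ on all of $\R^2$.

Since $g^{00}$ is constant, $[\nabla_x^k,\Bg]u$ is a sum of terms $\nabla_x^i(\nabla_xg)\cdot\nabla_x^{k-i}\pa u$. By the Gagliardo--Nirenberg and Moser inequalities, its $L^2$ norm is $O(\norm{\pa u}_{L^\infty}\norm{\nabla_x^k\pa u}_{L^2})$. The energy inequality on $\R^2$ therefore gives
\begin{equation}\label{tame}
\norm{\pa u(t)}_{H^k}\lesssim e^{C_k\sqrt t}\norm{\pa u(t_0)}_{H^k}\le h^{-C_k'}.
\end{equation}
In particular $|\nabla_x\pa u|\le h^{-C_1}$ for some $C_1$.

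Next, apply \eqref{energy} in $\Omega^-_t$ with $w=1$ and $\phi=\pa_\alpha u$, and sum over $\alpha$. We have $|\Bg\phi|\lesssim|\pa u||\pa^2u|$. The components of $\wh\phi$ in \eqref{flux} are derivatives of $\phi$ tangent to $\Sigma$, so \eqref{bdry} bounds the boundary term by $h^{2\gamma}\ell^C$. For the resulting energy $E\sim\norm{\pa^2u}_{L^2(\Omega_t^-)}$ we obtain
\[
(E^2)'\le Ch^{\gamma/2}E^2+h^{2\gamma}\ell^C.
\]
With \eqref{int:data}, this gives $E\le h^\gamma\ell^C$.

We conclude with a logarithmic inequality of Brezis--Gallouet type \cite{BG}. Let $x\in\Omega_t^-$. Integrate along each ray from $x$ up to the first boundary point, and average over the directions:
\[
|\phi(x)|\le\sup_{\pa\Omega_t^-}|\phi|+\frac1{2\pi}\int_{\Omega_t^-}\frac{|\nabla_x\phi(x')|}{|x-x'|}\,dx'.
\]
The part $|x-x'|\le h^{C_1+1}$ contributes $O(h)$. By the Cauchy--Schwarz inequality, the rest contributes $O(\ell^{1/2}E)$. Thus $|\pa u|\le h^\gamma\ell^C$ in $\Omega_t^-$, which improves \eqref{boot:int}.

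By \eqref{tame} and the local existence theorem \cite[Theorem 6.4.11]{Ho}, the solution continues to $t=K\ell^2$, with $|u|\le h^{\gamma/2}$ and $|\pa u|\lesssim t^{-1/2}$. Together with Lemma~\ref{lem:early}, this proves the last assertion of Theorem~\ref{thm:main}. Letting $K\uparrow\Lambda^{-2}$ gives the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:deg}.

\section{The upper bound}\label{sec:upper}

\subsection{Choice of a characteristic}
Set $M(q)=\max\{B(q',\theta):q'\ge q,\ \theta\in\mathbb S^1\}$. The next lemma replaces any nondegeneracy assumption on the data.

\begin{lem}\label{lem:point}
Let $\Lambda'\in[\Lambda/2,\Lambda)$. There is a point $(q_0,\theta_0)$ with $q_0<1$, $\Lambda_0:=B(q_0,\theta_0)>\Lambda'$ and $B_q(q_0,\theta_0)<0$, such that
\begin{equation}\label{touch}
\lim_{q\to q_0}\frac{M(q)-B(q,\theta_0)}{q-q_0}=0.
\end{equation}
Moreover, there is $c>0$ such that for $(q,\theta)$ in a fixed neighborhood of $(q_0,\theta_0)$,
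\begin{equation}\label{record}
B_\eps(q',\theta)\le B_\eps(q,\theta)-c(q'-q)\qquad\text{for }q\le q'\le1.
\end{equation}
\end{lem}

\begin{proof}
The function $M$ is Lipschitz and nonincreasing, and it goes from $\Lambda$ to $M(1)=0$. So there is a point $q_0$ with $M(q_0)>\Lambda'$ at which $M$ is differentiable and $M'(q_0)<0$. Then $M(q)<M(q_0)$ for all $q>q_0$, and hence $M(q_0)=B(q_0,\theta_0)$ for some $\theta_0$. The function $M-B(\cdot,\theta_0)$ is nonnegative and vanishes at $q_0$, so its derivative there is zero. This gives \eqref{touch} and $B_q(q_0,\theta_0)<0$.

The quotient $(B(q,\theta)-B(q',\theta))/(q'-q)$ extends continuously to $q'=q$. It is positive when $(q,\theta)=(q_0,\theta_0)$ and $q'\in[q_0,1]$. Compactness and \eqref{Aeps} give \eqref{record}.
\end{proof}

Fix such a point, and set
\[
t_*=(\ell/\Lambda_0)^2,\qquad L=t_*/\ell,\qquad p_0=1/G(\theta_0).
\]
Since $\Lambda/(2\norm A_{L^\infty})\le|G(\theta_0)|\le\norm G_{L^\infty}$, the size of $p_0$ is controlled independently of $\Lambda'$. We introduce the coordinates
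\begin{equation}\label{coords}
\tau=\frac{t-t_*}L,\qquad y=\ell(\theta-\theta_0),\qquad\zeta=e^\xi=\frac{h-\rho}L.
\end{equation}
Thus $\zeta$ is the distance to the front $\rho=h$, measured in units of $L$. The goal of this section is the following.

\begin{prop}\label{prop:affine}
There is $\zeta_1\in(0,1)$, depending only on $g,u_0,u_1$, with the following property. Fix $(q_0,\theta_0)$ as above, $\eta\in(0,1)$, $R\ge1$ and $k\geq0$. If $u$ is a solution on $[0,(1+\eta)t_*]$, then
\[
u=-p_0\zeta+o(1)\qquad\text{in }C^k\big(\{\zeta_1/4\le\zeta\le\zeta_1,\ |\tau|\le R,\ |y|\le R\}\big).
\]
\end{prop}

We will work in the region
\[
\cC=\Big\{\xi_0\le\xi\le\xi_1,\quad|\tau|\le R+C_2(\xi_1-\xi),\quad|y|\le R+2C_2(\sqrt{\zeta_1}-\sqrt\zeta)\Big\},
\]
where $\xi_1=\ln\zeta_1$ and $\xi_0=-\gamma_0\ell$. Here $C_2$ is a large absolute constant. We choose $\zeta_1$ first, then $\gamma_0\in(0,\frac15]$ small depending on $(q_0,\theta_0)$ and $\eta$, and finally $\eps$. In $\cC$ we have $|(\xi,\tau,y)|\le C\gamma_0\ell$ with an absolute constant $C$. Since $t=t_*(1+\tau/\ell)$, we may assume that $t\le(1+\eta)t_*$ there. The slices $\cC_\xi$ are rectangles with sides at least $2$ and area $O(\ell)$.

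\subsection{The profile in the rarefaction region}

\begin{lem}\label{lem:profile}
If $\gamma_0$ is small, then in $\cC$ we have $\bar u=-\zeta\bar p$, where
\begin{equation}\label{pbar}
|\bar p-p_0|+|q-q_0|\le C\ell^{-1}|(\xi,\tau,y)|+o(1),\qquad|\pa_{\xi,\tau,y}^k\bar p|\lesssim\ell^{-1}\quad(k\ge1).
\end{equation}
Here $q$ is determined by $\rho=\bar Y$, and $C$ does not depend on $\gamma_0$.
\end{lem}

\begin{proof}
For $(q,\theta)$ near $(q_0,\theta_0)$ and $\sigma\sim\ell$, define
\[
H[f]=\sigma\int_0^{1-q}f(q+x,\theta)\,e^{\sigma(B_\eps(q+x,\theta)-B_\eps(q,\theta))}\,dx.
\]
By \eqref{record}, the exponent is at most $-c\sigma x$. The exponent and all its derivatives with respect to $(q,\theta,\ln\sigma)$ are $O(\sigma x)$. Terms coming from the upper endpoint are exponentially small in $\ell$. Hence $H[1]\sim1$, the functions $H[1]$ and $H[A_\eps]$ have bounded derivatives of all orders in $(q,\theta,\ln\sigma)$, and $H[A_\eps]/H[1]=A_\eps(q,\theta)+O(\ell^{-1})$.

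By \eqref{YU},
\begin{equation}\label{laplace}
L\zeta=h-\bar Y=\frac h\sigma e^{\sigma B_\eps}H[1],\qquad\bar p=\frac{(1+\tau/\ell)^{-1/2}}{\Lambda_0}\cdot\frac{H[A_\eps]}{H[1]}.
\end{equation}
Taking the logarithm of the first identity, we get
\[
\frac\xi\ell=-1+\Big(1+\frac\tau\ell\Big)^{\frac12}\frac{B(q,\theta)}{\Lambda_0}+o(1)
\]
in every $C^k$ norm in the variables $(q,\theta,\tau/\ell)$. The main term vanishes at $(q_0,\theta_0,0)$, and its $q$-derivative there is negative. By the implicit function theorem, $q$ is a smooth function of $(\xi,\tau,y)/\ell$ in a fixed neighborhood of the origin. It has uniformly bounded derivatives and equals $q_0+o(1)$ at the origin. By \eqref{laplace}, the same holds for $\bar p$, whose value at the origin is $A(q_0,\theta_0)/\Lambda_0+o(1)=p_0+o(1)$.
\end{proof}

\begin{lem}\label{lem:data}
If $\gamma_0$ is small, then for every $k$,
\[
|\pa^k_{\xi,\tau,y}(u-\bar u)|\le\zeta^{7/4}\qquad\text{on }\cC_{\xi_0}.
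\]
\end{lem}

\begin{proof}
On this slice, $\zeta=h^{\gamma_0}$. Fix a point of it, with $t=T$, $\theta=\theta_1$ and $\rho=\bar Y(T,q_1,\theta_1)$. Then $|q_1-q_0|\le C\gamma_0$ and $|\theta_1-\theta_0|\lesssim\ell^{-1}$. Put $q_-=q_1-\ell^{-1}$. By \eqref{touch} and \eqref{Aeps}, for small $\gamma_0$,
\[
\max_{q\ge q_-}B_\eps\le B_\eps(q_1,\theta_1)+\frac{\Lambda_0\gamma_0}{50}.
\]
We have $\sigma\le2\ell/\Lambda_0$. By \eqref{laplace}, $he^{\bar\lambda}\sim\ell^2h^{\gamma_0}$ at $(T,q_1,\theta_1)$. Hence $he^{\bar\lambda}\lesssim\ell^2h^{24\gamma_0/25}$ for $t\le T$ and $q\ge q_-$. So $(T,q_-)$ is admissible with $K=2\Lambda_0^{-2}$ and $\gamma=\frac9{10}\gamma_0$. Let $u_a$ be given by Proposition~\ref{prop:stab} with $m\ge k$ and $N=2$.

Consider $t=T$, $\theta=\theta_1$ and $|q-q_1|\le\ell^{-1}$. There $\bar Y_q\sim\ell^2h^{\gamma_0}$, and by \eqref{laplace} all derivatives of $h^{-\gamma_0}(\bar Y,\bar U)$ are bounded by powers of $\ell$. By \eqref{approx}, the functions $h^{-\gamma_0}(Y,U)$ differ from these by $\cO(h^{2\gamma-\gamma_0})$. So our point has the form $\rho=Y(T,q,\theta_1)$ with $q=q_1+O(h^{2\gamma-\gamma_0}\ell^C)$. In particular $q>q_-$, and Proposition~\ref{prop:stab} applies to it.

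By the chain rule, each derivative of $h^{-\gamma_0}u_a$ in $(\xi,\tau,y)$ is a polynomial in $\ell$, in $h^{\gamma_0}/Y_q$, and in $h^{-\gamma_0}(h-Y,U)$ and their derivatives. The same formula holds for $\bar u$. Hence these derivatives of $u_a-\bar u$ are $O(h^{2\gamma}\ell^C)$ at our point. Since $2\gamma=\frac95\gamma_0>\frac74\gamma_0$, the lemma follows.
\end{proof}

\subsection{The equation in logarithmic distance}
Multiply \eqref{polar} by $L^2\zeta$. In the coordinates \eqref{coords}, it becomes
\begin{equation}\label{eq:xi}
\begin{aligned}
\frac a\zeta(u_{\xi\xi}-u_\xi)&-2b^tu_{\xi\tau}-2t_*b^\theta u_{\xi y}-\zeta u_{\tau\tau}+2\zeta t_*c^{t\theta}u_{\tau y}+\zeta t_*^2c^{\theta\theta}u_{yy}\\
&+\ell^{-1}\big(-t_*f^\rho u_\xi+\zeta t_*^2f^\theta u_y\big)=0.
\end{aligned}
\end{equation}
Write $u=-\zeta p$. Then $a/\zeta=-p\,(G(\theta)+O(\zeta p))$ is a smooth function of $(p,\zeta,\theta)$, equal to $-1$ at $(p_0,0,\theta_0)$. Set
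\[
D=(D_0,D_1,D_2)=(\pa_\xi,\pa_\tau,\sqrt\zeta\,\pa_y),\qquad\nabla=(\pa_\tau,\pa_y).
\]
After division by $a/\zeta$, equation \eqref{eq:xi} takes the form
\begin{equation}\label{eq:P}
\cP u+\ell^{-1}\sum_ik^iD_iu=0,
\end{equation}
where
\[
\cP=\cP_0+\sum_{i=1}^2\sum_{j=0}^ik^{ij}D_iD_j,\qquad\cP_0=\pa_\xi^2+2\pa_\xi\pa_\tau-\zeta\pa_y^2-\pa_\xi.
\]
By \eqref{coef}, the $k^i$ and $k^{ij}$ are smooth functions of $(p,\sqrt\zeta,t_*/r,\theta)$ near $(p_0,0,1,\theta_0)$, and \emph{the $k^{ij}$ vanish at this point}. Their bounds depend only on $g,u_0,u_1$. In $\cC$ we have $t_*/r=1+O(\gamma_0)$, and all derivatives of $t_*/r$ and of $\theta$ are $O(\ell^{-1})$.

Let $\mathcal F$ be the left side of \eqref{eq:P} with $u$ replaced by $\bar u$ everywhere. We claim that
\begin{equation}\label{res}
|\pa_{\xi,\tau,y}^k\mathcal F|\lesssim\ell^{-1}\zeta^2.
\end{equation}
Indeed, \eqref{ubar} reads
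\[
\frac{G\bar u}\zeta(\bar u_{\xi\xi}-\bar u_\xi)-2\bar u_{\xi\tau}-\frac{t_*}{\ell t}\bar u_\xi=0.
\]
The coefficients in \eqref{eq:xi} differ from these by $O(\zeta)$ in the first line and by $O(\zeta/\ell)$ in the second. By \eqref{pbar}, we have $\bar u_\xi=O(\zeta)$, while $\bar u_{\xi\xi}-\bar u_\xi$ and $\nabla\bar u$ are $O(\zeta/\ell)$. All these bounds persist under differentiation, which proves \eqref{res}.

Now let $v=u-\bar u$, so that $p=\bar p-v/\zeta$. We have $D_iD_j\bar u=O(\zeta/\ell)$ for $i\ge1$, and $D\bar u=O(\zeta)$. Subtracting the two equations therefore gives
\begin{equation}\label{eq:v2}
\cP v=\ell^{-1}\Big(\wt kv-\sum_ik^iD_iv\Big)-\mathcal F.
\end{equation}
Here $k^i$ and $k^{ij}$ are evaluated at $p$, and $\wt k$ is a smooth function of $(\xi,\tau,y,v/\zeta)$ that is bounded together with all its derivatives.

\subsection{Proof of Proposition~\ref{prop:affine}}
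Let $W=\pa_\xi+\pa_\tau$ and
\[
\mathsf e_0[\phi]=(W\phi)^2+\phi_\tau^2+\zeta\phi_y^2+\tfrac1{20}\phi^2.
\]
Since $\cP_0=W^2-\pa_\tau^2-\zeta\pa_y^2-\pa_\xi$, a direct computation gives
\begin{align*}
&\pa_\xi\mathsf e_0+\pa_\tau\big((W\phi-\phi_\tau)^2\big)-2\zeta\pa_y(\phi_yW\phi)-2W\phi\cdot\cP_0\phi\\
&\qquad=2\phi_\xi W\phi+\zeta\phi_y^2+\tfrac1{10}\phi\phi_\xi\le\tfrac{13}5\,\mathsf e_0.
\end{align*}
For the inequality we used $\phi_\xi=W\phi-\phi_\tau$, which gives $2\phi_\xi W\phi\le\frac52(W\phi)^2+2\phi_\tau^2$ and $\phi\phi_\xi\le\frac12\phi^2+(W\phi)^2+\phi_\tau^2$.

To pass from $\cP_0$ to $\cP$, we use
\[
2D_iD_j\phi\,D_l\phi=D_i(D_j\phi\,D_l\phi)+D_j(D_i\phi\,D_l\phi)-D_l(D_i\phi\,D_j\phi)+O(|D\phi|^2).
\]
The error comes from $[D_0,D_2]=\frac12D_2$. It follows that there is an absolute constant $\eta_1>0$ with the following property. If
\begin{equation}\label{ksmall}
|k^{ij}|+|Dk^{ij}|\le\eta_1,
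\end{equation}
then there are quadratic forms $\mathsf e[\phi]\sim|D\phi|^2+\phi^2$ and $\mathsf f_1,\mathsf f_2$ such that
\begin{equation}\label{redshift}
\pa_\xi\mathsf e+\pa_\tau\mathsf f_1+\sqrt\zeta\,\pa_y\mathsf f_2\le\tfrac{14}5\,\mathsf e+2W\phi\cdot\cP\phi,\qquad|\mathsf f_1|+|\mathsf f_2|\le C_2\mathsf e.
\end{equation}
This fixes the absolute constant $C_2$. As $\xi$ increases, the sides of $\cC_\xi$ move inward with speeds $C_2$ and $C_2\sqrt\zeta$. Hence the lateral boundary terms have a favorable sign when \eqref{redshift} is integrated over $\cC_\xi$.

Fix $m\ge k+4$, and set
\[
E(\xi)^2=\sum_{j\le m}\int_{\cC_\xi}\mathsf e[\nabla^jv]\,d\tau\,dy.
\]
By Lemma~\ref{lem:data}, $E\le\ell^{-1/2}\zeta^{3/2}$ at $\xi=\xi_0$. We assume that
\begin{equation}\label{boot:xi}
\norm{v/\zeta}_{H^m(\cC_\xi)}+\norm{Dv/\zeta}_{H^m(\cC_\xi)}\le\ell^{-\frac14}
\end{equation}
on an interval starting at $\xi_0$, and we improve this bound. The Sobolev and product inequalities hold uniformly on the rectangles $\cC_\xi$. Thus $p-\bar p$ and $Dp$ are $o(1)$. By \eqref{pbar},
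\[
|k^{ij}|+|Dk^{ij}|\le C'\sqrt{\zeta_1}+C\gamma_0+o(1),
\]
where $C'$ depends only on $g,u_0,u_1$. We choose $\zeta_1$ and then $\gamma_0$ so that \eqref{ksmall} holds.

For $j\le m$, the commutator $[\nabla^j,\cP]v$ is a sum of terms
\[
\nabla^b(k^{il})\cdot\nabla^{j-b}D_iD_lv,\qquad1\le b\le j,\quad i\in\{1,2\}.
\]
The first factor is the sum of a function that is $O(\ell^{-1})$ in $L^\infty$ and one that is $O(\ell^{-1/4})$ in $H^{m-b}$. Since $D_i$ is a bounded multiple of a component of $\nabla$, the second factor is $O(E)$ in $H^{b-1}$. In two dimensions $H^{m-b}\cdot H^{b-1}\subset L^2$, so the commutator is $o(1)E$ in $L^2$. The first term on the right of \eqref{eq:v2} is $O(\ell^{-1}E)$ in $H^m$. By \eqref{res} and the bound on the area of $\cC_\xi$, we have $\norm{\mathcal F}_{H^m}\lesssim\ell^{-1/2}\zeta^2$. Altogether,
\[
(E^2)'\le3E^2+C\ell^{-\frac12}\zeta^2E.
\]
Since $\int_{-\infty}^{\xi_1}\zeta^{1/2}\,d\xi\le2$, Gronwall's inequality gives
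\[
E(\xi)\lesssim\ell^{-\frac12}\zeta^{\frac32}.
\]
This improves \eqref{boot:xi}, so the estimate holds throughout $\cC$.

By Sobolev's inequality, $v$ and $v_\xi$ are $o(1)$ together with $m-2$ derivatives in $(\tau,y)$. Equation \eqref{eq:v2} then controls the remaining derivatives in $\xi$. Finally, on bounded sets of $(\xi,\tau,y)$ we have $\bar p=p_0+o(1)$ in $C^k$, by \eqref{pbar}. This proves the proposition.\qed

\subsection{End of the proof of Theorem~\ref{thm:main}}
Let $\delta_0=\zeta_1/(2\norm G_{L^\infty})$, decreased if necessary so that $g$ is defined on $[-\delta_0,\delta_0]$. It does not depend on $\Lambda'$ or $\eta$. Suppose that a solution exists on $[0,(1+\eta)t_*]$ and that $\eps$ is small. By Proposition~\ref{prop:affine}, $|u|>\delta_0$ at the point $\zeta=\zeta_1$, $\tau=y=0$. In the original variables, this means that
\[
\eps^2T_\eps(\delta_0)\le(1+\eta)\Big(\frac{2\ln(1/\eps)}{\Lambda_0}\Big)^2
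\]
for small $\eps$. Let $\eps\to0$, and then $\eta\to0$ and $\Lambda'\to\Lambda$. Since $T_\eps(\delta)\le T_\eps(\delta_0)$, this and Section~\ref{sec:lower} complete the proof.\qed

\section{Loss of hyperbolicity}\label{sec:deg}

We prove the upper bound in Theorem~\ref{thm:deg}. Here $G\equiv\varphi'(0)$ and $p_0>0$. Fix $(q_0,\theta_0)$ and $\eta$ as in Section~\ref{sec:upper}. Suppose that, along a sequence $\eps\to0$, there is a solution $u>u_*$ on $[0,(1+\eta)t_*]$. It suffices to derive a contradiction.

After a rotation, $\theta_0=0$. Use the affine coordinates
\[
X=L^{-1}\big(x-(t_*+h,0)\big),\qquad s=\tau-X_1.
\]
On bounded sets, $\zeta=s+O(\ell^{-1})$ and $y=X_2+O(\ell^{-1})$ in every $C^k$ norm. Put $v=u+p_0s$ and $s_0=\zeta_1/2$. By Proposition~\ref{prop:affine}, on any fixed bounded subset of $\{s=s_0\}$, the function $v$ and its derivatives of order at most $5$ are $o(1)$.

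In the coordinates $(s,X)$, the equation is $(1-\varphi)u_{ss}+2\varphi\,\pa_1u_s-\varphi\Delta u=0$. Hence
\begin{equation}\label{eq:deg}
v_{ss}+2\mu(u)\pa_1v_s-\mu(u)\Delta v=0,\qquad\mu:=\frac\varphi{1-\varphi}.
\end{equation}
On the compact interval $I=[u_*,-p_0s_0/2]$ we have $0\le\varphi<1$. So $\mu$ is smooth there, with $\mu\ge0$ and $\mu'\ge0$.

Let $s_1=s_0+2|u_*|/p_0$, and consider the discs $\mathcal B_s=\{|X|\le1+C_3(s_1-s)\}$ for $s_0\le s\le s_1$. Here $C_3=2\max_I(\mu+\sqrt\mu)$. With $\nabla=\nabla_X$, set
\[
E(s)^2=\sum_{j\le4}\int_{\mathcal B_s}\big(|\nabla^jv_s|^2+\mu(u)|\nabla^{j+1}v|^2+|\nabla^jv|^2\big)\,dX.
\]
Then $E(s_0)=o(1)$. As long as $E$ is below a small constant, Sobolev's inequality gives $u\in I$, $u_s\le-p_0/2$ and $|\nabla u|\le1$.

If $\phi_{ss}+2\mu\pa_1\phi_s-\mu\Delta\phi=F$, then
\begin{align*}
&\pa_s\big(\phi_s^2+\mu|\nabla\phi|^2\big)+2\pa_1(\mu\phi_s^2)-2\operatorname{div}(\mu\phi_s\nabla\phi)\\
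&\qquad=\mu'u_s|\nabla\phi|^2+2\mu'(\pa_1u)\phi_s^2-2\mu'\phi_s\nabla u\cdot\nabla\phi+2\phi_sF.
\end{align*}
Take $\phi=\nabla^jv$ with $j\le4$. Differentiating \eqref{eq:deg} gives $|F|\lesssim\mu'|\nabla^{j+1}v|+|F'|$, where $F'$ involves at most four spatial derivatives of $v$ and $v_s$. The product inequalities give $\norm{F'}_{L^2}\lesssim\norm v_{H^4}+\norm{v_s}_{H^4}\lesssim E$. By the choice of $C_3$, the boundary terms have a favorable sign. Therefore
\[
(E^2)'\le CE^2+\sum_{j\le4}\int_{\mathcal B_s}\mu'\Big(-\frac{p_0}2|\nabla^{j+1}v|^2+C|\nabla^{j+1}v||\nabla^jv_s|\Big)dX\le C'E^2.
\]
The last step uses $\mu'\ge0$ and Young's inequality. No positive lower bound for $\mu$ is needed.

By continuity, $E=o(1)$ on all of $[s_0,s_1]$. At $s=s_1$ and $X=0$ we obtain $u=-p_0s_1+o(1)<u_*$, which is a contradiction. Hence $\eps^2T_\eps\le(1+\eta)t_*$ for small $\eps$. Letting $\eta\to0$ and $\Lambda'\to\Lambda$ completes the proof of Theorem~\ref{thm:deg}.\qed

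\section{Coefficients depending on the gradient}\label{sec:gen}

We now prove Theorem~\ref{thm:gen}. After rescaling, the coefficients are $g(u,h\pa u)$. The proof of Lemma~\ref{lem:point} gives a point with $q_0>q_*$ and with $\Lambda_0$ as close to $\Lambda_*$ as we wish. If $\gamma_0$ is small, the proof of Proposition~\ref{prop:affine} uses only admissible pairs with $q_--\ell^{-1}\ge q_*$. For these pairs, \eqref{H} and \eqref{Aeps} give
\begin{equation}\label{nocomp}
\bar\lambda\ge-C\qquad\text{on }\mathcal R.
\end{equation}
We go through the new terms in each step. Section~\ref{sec:lower} is not needed.

\subsection{Early times}
The right side of \eqref{early:comm} acquires the terms $|\pa Z^ju||\pa Z^{\le k+1}u|$, which obey the same $L^2$ bound. So Section~\ref{sec:prelim} is unchanged. In Lemma~\ref{lem:exact} we have $D\ge h$, so $h\pa u/D$ satisfies the same bounds as $u/D$. The construction of $Y$ is therefore also unchanged.

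\subsection{The approximate solution}
The coefficients in \eqref{ET} are now evaluated at $(U,h\Pi)$, where $\Pi=P\nu+U_jdz^j$. The functions in \eqref{coef} differ from their values at $(U,0)$ by $h\Pi$ times smooth functions. In addition, $\kappa^{-1}\pa_q\cE$ contains the new term
\[
h\kappa^{-1}(\pa_q\Pi_\mu)\,(\pa_{\pi_\mu}g)(\nu,\nu).
\]
In Cartesian components,
\[
\kappa^{-1}\pa_q\Pi=\kappa^{-1}P_q\,\nu+P_j\,dz^j-r^{-1}(U_\theta-PY_\theta)\,d\theta.
\]
So the only new contribution without an explicit factor $h$ is
\[
e^{-\lambda}P_q\cdot\pa_{\pi_\mu}g^{\alpha\beta}(U,h\Pi)\,\nu_\alpha\nu_\beta\nu_\mu.
\]
Since $G_1\equiv0$, the last factor is a sum of terms each containing $U$, $Y_j$ or $h$.

Thus (S) remains true with three changes: the smooth function may depend on $h\Pi$, the factor $e^{-\lambda}P_q$ may occur, and the required small factor may be $h$. By \eqref{nocomp}, $e^{-\lambda}P_q\in\cO(1)$, and its differences lie in $\cO(h^b)$ when those of $(P,\lambda)$ do. Hence Lemmas~\ref{lem:gain} and~\ref{lem:exact} and Proposition~\ref{prop:approx} hold as stated.

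\subsection{The energy estimates}
By \eqref{nocomp} we have $\kappa\gtrsim h$, so \eqref{ua1} gives $h|\pa^2u_a|\lesssim t^{-1/2}$. Under the bootstrap assumption of Section~\ref{sec:energy}, we therefore still have $|\pa g|\lesssim t^{-1/2}$. The change $O(h|\pa v|)$ in the metric does not affect \eqref{sign}. The right side of \eqref{eq:v} acquires a term bounded by $Ch|\pa v||\pa^2u_a|\lesssim t^{-1/2}|\pa v|$. After $j$ differentiations, the new terms with $j+1$ derivatives on $v$ are bounded by
\[
Ch\big(|\pa^2u_a|+|\pa^2v|\big)|\pa^{j+1}v|\lesssim t^{-\frac12}|\pa^{j+1}v|.
\]
Thus \eqref{higher} and Proposition~\ref{prop:stab} hold, and so does Lemma~\ref{lem:data}.

\subsection{The rarefaction region}
In $\cC$, the covector $h\pa u/\zeta$ equals $h/(L\zeta)$ times a linear function of $Du/\zeta$ with bounded smooth coefficients. Since $\zeta\ge h^{1/5}$, we have $h/\zeta\le h^{1/2}\zeta$.

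When $u=\bar u$, the coefficients in the first line of \eqref{eq:xi} thus change by $O(h^{1/2}\zeta)$, and those in the second line by $O(h^{1/2}\zeta/\ell)$. So \eqref{res} still holds. The functions $k^i$ and $k^{ij}$ acquire the additional argument $h\pa u/\zeta$, which is $o(1)$ under \eqref{boot:xi}. The right side of \eqref{eq:v2} acquires further terms of the form $\ell^{-1}\wt k^iD_iv$. The coefficients $\wt k,\wt k^i$ now depend smoothly on $(v/\zeta,Dv/\zeta)$.

Assumption \eqref{boot:xi} controls $Dv/\zeta$ in the same norm as $v/\zeta$, so the commutator and product estimates are unchanged. To verify \eqref{ksmall}, we also need $D^2v/\zeta$ to be bounded. For $\nabla Dv$ this follows from Sobolev's inequality, and for $v_{\xi\xi}$ it follows from \eqref{eq:v2}. Hence Proposition~\ref{prop:affine} holds, and the upper bound follows as at the end of Section~\ref{sec:upper}.

\subsection{Choice of the data}
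Choose $\omega^0$ with $G(\omega^0)\ne0$. Let $\chi\ge0$ be smooth, radial, nonincreasing in $|x|$, and positive exactly for $|x|<\frac12$. Take
\[
u_0=0,\qquad u_1(x)=-G(\omega^0)\,\chi\big(x-\tfrac12\omega^0\big).
\]
The Radon transform of $\chi$ is nonincreasing on $[0,\infty)$ and is positive exactly on $(-\frac12,\frac12)$. By \eqref{F0}, for $q\ge\frac12$ we have $G(\omega^0)A(q,\omega)\ge0$, with strict inequality exactly when $q<\frac12(1+\omega\cdot\omega^0)$. Choose $q_*<1$ so close to $1$ that $G$ has the sign of $G(\omega^0)$ whenever $\omega\cdot\omega^0>2q_*-1$. Then \eqref{H} holds. This completes the proof of Theorem~\ref{thm:gen}.\qed

\end{document}
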